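# Complete Calabi–Yau metrics in the complement of three or more divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold of dimension $n$. Let $D=D_1+\dots+D_k$ be a simple normal crossings anticanonical divisor whose components have proportional classes. We prove that $X\setminus D$ carries a complete Ricci-flat Kähler metric whenever $k<n$. This was known for $k=1$ (Tian–Yau) and $k=2$ (Collins–Li). For $k\ge2$ we obtain a $\binom k2$-parameter family, which is new even when $k=2$. The proof uses explicit barriers and the maximum principle, and involves no gluing.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n\ge2$, let $D\in|-K_X|$, and put $M=X\setminus D$. Then $M$ has a holomorphic volume form $\Omega$ with polar divisor $D$. The *Tian–Yau problem* asks when $M$ has a complete Ricci-flat Kähler metric. For $D=D_1+\dots+D_k$ with simple normal crossings, the best previous results are the following.

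* Tian and Yau [TY] solved the case $k=1$.
* Collins and Li [CL] solved the case of two proportional components, for $n\ge3$. Their metric has volume growth $r^{4n/(n+2)}$. They proposed an inductive gluing program for all $k<n$.
* Collins, Tong and Yau [CTY] solved the real Monge–Ampère equation that should give the leading asymptotics in that program. This equation has been studied further in [CT, CFT, LLMZ]. These works do not construct the Kähler metrics.

J. Liu's recent existence theorem [L] concerns Euclidean volume growth and does not cover this setting. To my knowledge, no case with $3\le k<n$ was known. One of the simplest is the complement in $\mathbb P^4$ of two hyperplanes and a cubic.

We settle the proportional case for all $k<n$. Since $\operatorname{Pic}X$ is torsion-free, proportionality means that $\mathcal O(D_i)=L^{d_i}$ for an ample line bundle $L$ and integers $d_i>0$. Choose a Hermitian metric $h$ on $L$ and defining sections $\sigma_i$ such that
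$$x_i=-\tfrac1{d_i}\log|\sigma_i|_h^2\ \ge 1 .$$
Put
$$m=n-k+1,\qquad y=(x_1-x_k,\dots,x_{k-1}-x_k),\qquad s=x_k,\qquad \varrho^2=|y|^2+s^{\frac{m+1}m}.$$
The function $\varrho\ge1$ is proper on $M$. For a positive definite symmetric $(k-1)\times(k-1)$ matrix $Q$, put
$$\Phi_Q=\tfrac12\,y\cdot Qy+\tfrac m{m+1}\,b\,s^{\frac{m+1}m},\qquad b=(\det Q)^{-1/m}.$$
Other choices of $h$ and $\sigma_i$ change $\Phi_Q$ by $O(\varrho)$. We write $dd^c=\sqrt{-1}\partial\bar\partial$. Let $\mu$ be the positive constant multiple of $|\Omega|^2$ normalized in Lemma 2.1.

**Theorem.** *Let $X$ be a Fano manifold of dimension $n$. Let $D=D_1+\dots+D_k\in|-K_X|$ have simple normal crossings and proportional components, with $2\le k\le n-1$. Let $\beta$ be a smooth closed real $(1,1)$-form on $X$. For every $Q>0$ there is $u\in C^\infty(M)$ such that $\omega=\beta+dd^cu$ is a complete Kähler metric with $\omega^n=\mu$. In particular $\omega$ is Ricci-flat. With $\delta=1/(4m)$ and a fixed point $o\in M$,*
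$$|u-\Phi_Q|\le C\varrho^{2-\delta},\qquad \operatorname{Vol}B_\omega(o,r)\le Cr^{\,k-1+\frac{2m}{m+1}}\quad(r\ge1).$$
*Different matrices $Q$ give different Kähler forms.*

For $k=2$ the exponent is $3-2/n<4n/(n+2)$, so these are not the Collins–Li metrics.

**Corollary.** *Let $D$ be a simple normal crossings anticanonical divisor with proportional components in a Fano manifold $X$ of dimension $n\ge2$. (Proportionality is automatic in Picard rank one.) Then $X\setminus D$ has a complete Ricci-flat Kähler metric, except possibly in two cases:*

* *$X$ is a quadric and $D$ consists of $n$ hyperplane sections;*
* *$X=\mathbb P^n$ and $D$ consists of a quadric and $n-1$ hyperplanes.*

*Proof.* For $k<n$, use [TY] and the Theorem. By Kobayashi–Ochiai [KO], $\sum d_i\le n+1$; the sum equals $n+1$ only for $\mathbb P^n$, and equals $n$ only for a quadric. So $k=n$ gives the two listed cases. If $k=n+1$, then $M=(\mathbb C^*)^n$ has a complete flat metric. ∎

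We do not treat $k=n$ or non-proportional components. Our asymptotics also differ from those predicted in [CL, CTY], and we make no claim about metrics with those asymptotics.

**Method.** We use barriers and the maximum principle, as Santoro [Sa] did for the asymptotics of the Tian–Yau metric. She successively corrects an explicit potential in $-\log|\sigma|^2$. She then traps the true solution by the Monge–Ampère maximum principle, with barriers that are uniform along the perturbed equations $\omega^n=e^{f+\epsilon u}\omega_0^n$. Our existence proof for singular $D$ has three main ingredients.

1. The model $\Phi_Q$ is the product of a flat $(\mathbb C^*)^{k-1}$ with the $m$-dimensional Calabi ansatz. At scale $r$ we have $|y|\sim r$, but $s\sim r^{2m/(m+1)}\gg r$. All the regions where gluing would be needed therefore collapse into the hyperplane $s=0$. A barrier linear in $s$ handles them all at once.
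2. The model is corrected scale by scale, from the outside in. This is Caffarelli's iteration, in the form used for non-collapsed Calabi–Yau metrics by Chiu–Székelyhidi [CS] and J. Liu [L].
3. We solve perturbed equations whose solutions are complete and have almost nonnegative Ricci curvature. As a result, bounds on the potential alone give both smoothness and completeness of the limit.

We also use ideas of Błocki [B] in Section 3 and of Savin [Sv] in Section 4.

## 2. Pointwise facts

The intersection $Z=D_1\cap\dots\cap D_k$ is smooth of dimension $m-1\ge1$. It is connected by the Lefschetz theorem, and the residue of $\Omega$ trivializes $K_Z$.

By Yau's theorem [Y], $c_1(L)|_Z$ contains a Ricci-flat metric. A Kähler metric on a submanifold that lies in the restriction of a Kähler class extends to a Kähler metric in that class [CGZ, Prop. 2.1]. So we may choose $h$ with curvature form $\omega_0>0$ such that $\omega_0|_Z$ is Ricci-flat. On $M$,
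$$dd^cs=\omega_0,\qquad dd^cy=0 .$$
Adding a multiple of $\omega_0$ to $\beta$ changes $u$ by a multiple of $s=O(\varrho^{2-\delta})$. We therefore assume that $0\le\beta\le\Lambda\omega_0$.

Write $\xi=(y,s)$ and $x_{\min}=\min_ix_i$. For $A\in\mathbb R$ and a real symmetric $k\times k$ matrix $H$, put
$$\omega(A,H)=A\omega_0+\sqrt{-1}\sum H_{ab}\,\partial\xi_a\wedge\bar\partial\xi_b .$$
Thus $dd^c\psi(\xi)=\omega(\psi_s,\nabla^2\psi)$.

**Lemma 2.1.** *The measure $\mu$ can be normalized so that the following hold at each point of $M$.*

*(a) If $x_{\min}$ is large, $A>0$ and $H\ge Ae^{-x_{\min}/4}I$, then*
$$\omega(A,H)^n=mA^{m-1}\det H\,\big(1+O(e^{-x_{\min}/4})\big)\mu .$$

*(b) If $A\ge1$ and $0<\lambda\le1$, then $\omega(A,\operatorname{diag}(1,\dots,1,\lambda))^n\ge cA^{m-1}\lambda\,\mu$.*

*(c) If $\omega(A,H)>0$, then $A>0$.*

*Proof.* The forms $\partial x_i$ extend to smooth sections of $T_X^*(\log D)$ over $X$. The measure $\mu$ extends to a smooth positive volume element on $T_X(-\log D)$.

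Suppose a point lies on exactly the divisors $D_i=\{z_i=0\}$ with $i\in I$. There the kernel of $\omega_0$ on $T_X(-\log D)$ is spanned by the vectors $z_i\partial_{z_i}$, $i\in I$, and $\partial x_j(z_i\partial_{z_i})=-\delta_{ij}/d_i$. So $\omega_0+\sqrt{-1}\sum\partial\xi_a\wedge\bar\partial\xi_a$ is positive definite on this bundle. By compactness its $n$-th power is at least $c\mu$.

Expand the power in (b). Every nonzero term is nonnegative, contains $\omega_0$ at least $n-k=m-1$ times, and contains $\lambda$ at most once. This proves (b).

For (c), restrict to $\bigcap_i\ker\partial x_i$, which is nonzero because $k<n$.

Near $Z$, this common kernel is a smooth subbundle of rank $m-1$. Choose a smooth complement that equals $\ker\omega_0$ along $Z$. Let $\omega_0'$ agree with $\omega_0$ on the subbundle and have the complement as its kernel. Then $\omega_0-\omega_0'$ vanishes along $Z$, so it is $O(e^{-x_{\min}/2})$ on $T_X(-\log D)$. Under the hypotheses of (a), as Hermitian forms,
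$$\omega(A,H)=\big(1+O(e^{-x_{\min}/4})\big)\Big(A\omega_0'+\sqrt{-1}\sum H_{ab}\,\partial\xi_a\wedge\bar\partial\xi_b\Big).\tag{2.1}$$
The last form is block diagonal. Its $n$-th power is $mA^{m-1}\det H\cdot g\mu$, where $g$ is smooth near $Z$. On $Z$, $g$ is a constant multiple of $\omega_0^{m-1}/|\operatorname{Res}\Omega|^2$, which is constant by Ricci-flatness. Normalize $\mu$ so that $g|_Z=1$. ∎

**Scaling.** For $r\ge1$ put
$$S=r^{\frac{2m}{m+1}},\qquad \ell^2=r^2/S=r^{\frac2{m+1}},\qquad \pi_r=(y/r,\ s/S),\qquad M_r=\{\varrho<r\}.$$
Then $M_r=\pi_r^{-1}(\mathcal B)$, where $\mathcal B=\{\varrho<1\}\subset\mathbb R^{k-1}\times[0,\infty)$. Let $\mathcal B_+=\mathcal B\cap\{s>0\}$.

For a function $\psi$ on the half-space, put $\psi^{[r]}=r^2\psi\circ\pi_r$. Note that $\Phi_Q^{[r]}=\Phi_Q$. With $J=\operatorname{diag}(1,\dots,1,r/S)$, we have $dd^c\psi^{[r]}=\omega(A,H)$, where
$$A=\ell^2\psi_s,\qquad H=J(\nabla^2\psi)J,\qquad mA^{m-1}\det H=m\psi_s^{m-1}\det\nabla^2\psi .$$
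The last expression equals $1$ for $\psi=\Phi_Q$. Its linearization there is
$$\mathcal L_Qv=\operatorname{tr}(Q^{-1}\nabla_y^2v)+\tfrac mb\,\partial_s\big(s^{1-1/m}v_s\big).$$

Since $S\ge r^{4/3}$ and $x_{\min}\ge s-|y|$, for large $r$ we have
$$|\pi_r|\le C\ \text{ and }\ s/S\ge c\,r^{-1/4}\quad\Longrightarrow\quad x_{\min}\ge r.\tag{2.2}$$
We use Lemma 2.1(a) only at such points, and only with $H\ge Ar^{-2}I$. The error is then $O(e^{-r/4})$.

## 3. Oscillation on a fibre through a contact point

The next lemma compensates for the fact that solutions are not functions of $\xi$ alone.

**Lemma 3.1.** *Let $O\subset\mathcal B_+$ be a closed Euclidean ball and let $\tau\in[\frac12,2]$. Suppose $u\in C^\infty(M_r)$ satisfies*
$$|u|\le Kr^2,\qquad \tau\beta+dd^cu>0,\qquad(\tau\beta+dd^cu)^n\le K\mu .$$
*Let $\psi$ be smooth on $O$, with $|\nabla\psi|\le K$, $\psi_s\ge K^{-1}$ and $\nabla^2\psi\ge K^{-1}I$. Suppose $u-\psi^{[r]}$ attains its minimum over $\pi_r^{-1}(O)$ at a point $p_*$ lying over the concentric ball of half the radius. Then, for $r\ge r_0(K,O)$,*
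$$\max\{u(p):\xi(p)=\xi(p_*)\}\le u(p_*)+C(K,O)\,r\ell .$$

*Proof.* **Charts.** Choose finitely many charts $(w,z)\in\{|w|<4\}\times\{|z_i|<c_0\}$, indexed by $\alpha$, such that the sets $\{|w|<1,z=0\}$ cover $Z$. We require that in each chart:

* $\sigma_i=z_ie_\alpha^{d_i}$ for a holomorphic frame $e_\alpha$ of $L$;
* $h_\alpha=-\log|e_\alpha|_h^2$ has bounded derivatives, and $h_\alpha(\cdot,0)$ is uniformly convex;
* $\beta=dd^cg_\alpha$ with $g_\alpha$ bounded.

To get convexity, choose $e_\alpha$ to remove the pluriharmonic part of the 2-jet of $h_\alpha$ at the centre. Then shrink the chart and rescale $w$.

On the universal cover of the chart minus $D$, put $\zeta_i=-\frac2{d_i}\log z_i$ and $\Xi=(\zeta_1-\zeta_k,\dots,\zeta_{k-1}-\zeta_k,\zeta_k)$. Then
$$\xi=\operatorname{Re}\Xi+(0,h_\alpha),\tag{3.1}$$
and $\mu$ is comparable to Lebesgue measure in $(w,\Xi)$.

**An upper bound.** Define
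$$U(\xi')=\max_\alpha\ \sup\{u+\tau g_\alpha:\ |w|\le1,\ \operatorname{Re}\Xi=\xi'\}.$$
The function $u+\tau g_\alpha$ is plurisubharmonic, so $U$ is convex by Hadamard's theorem. It is $O(r^2)$ on the dilate of a fixed neighbourhood of $O$. Hence, in the variables $(y/r,s/S)$, it is $Cr^2$-Lipschitz near $O$. By (3.1), $u\le U(\xi)+C\ell^2$ over $O$.

Let $\xi_*=(y_*,s_*)=\xi(p_*)$. Write $\Xi=(\Xi',\Xi_k)$ and introduce the coordinates
$$W=\big((\Xi'-y_*)/\ell,\ (\Xi_k-s_*)/\sqrt S\big)\in\mathbb C^k .$$
On $\mathcal D=\{|w|<3,|W|<4\}$ we have $|\pi_r-\pi_r(p_*)|\le C\ell/r=CS^{-1/2}$. So, for a suitable constant $C_1$, the functions
$$F_\alpha=\ell^{-2}\big(u+\tau g_\alpha-U(\xi_*)-C_1r\ell\big)$$
are plurisubharmonic and nonpositive on $\mathcal D$. Their complex Hessians in $(w,W)$ have determinant at most $C\ell^{-2n}\ell^{2(k-1)}S=C$.

**An integral bound.** Let $\mathcal D'=\{|w|\le2,|W|\le3\}$. The sub-mean value inequality along a chain of balls gives
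$$\int_{\mathcal D'}|F_\alpha|\le C\inf_{\mathcal D'}|F_\alpha| .$$
The deck group is a lattice of imaginary translations of $W$, with generators of length $o(1)$. So we can always choose lifts with $\operatorname{Im}W=o(1)$. In a chart where $U(\xi_*)$ is attained, the infimum is therefore at most $C_1r/\ell=C_1\sqrt S$.

This bound passes from a chart $\alpha$ to any chart $\alpha'$ whose set $\{|w|<1\}$ overlaps that of $\alpha$ on $Z$. Indeed, fix a small $w$-ball compactly contained in the overlap. The integral bound gives a point over this ball with $|W|\le1$ and $|F_\alpha|\le C\sqrt S$. By (3.1), that point has a lift in $\mathcal D'$ for the chart $\alpha'$. There $F_{\alpha'}=F_\alpha+O(\ell^{-2})$. As $Z$ is connected,
$$\int_{\mathcal D'}|F_\alpha|\le C\sqrt S\quad\text{for every }\alpha.\tag{3.2}$$

**The contact point.** Choose a chart and a lift $(w_*,W_*)$ of $p_*$ with $|w_*|\le1$ and $W_*=o(1)$. On the unit ball about this lift, the minimum property gives
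$$F_\alpha-F_\alpha(p_*)\ge\sqrt S\,\nabla\psi\cdot\operatorname{Re}(W-W_*)+\psi_s\big(h_\alpha-h_\alpha(p_*)\big)+c|\operatorname{Re}(W-W_*)|^2-o(1).$$
Here the derivatives of $\psi$ are evaluated at $\pi_r(p_*)$.

We have $h_\alpha=h_\alpha(w,0)+o(1)$, and $h_\alpha(\cdot,0)$ is uniformly convex. Also $2|\operatorname{Re}V|^2=|V|^2+\operatorname{Re}\sum V_a^2$. Hence there is a pluriharmonic polynomial $P=O(\sqrt S)$, vanishing at the centre, such that
$$G:=F_\alpha-F_\alpha(p_*)-P\ \ge\ c\big(|w-w_*|^2+|W-W_*|^2\big)-o(1).$$

The function $G$ vanishes at the centre and is at least $c/2$ on the boundary sphere. Let $E$ be the set of points where $G$ is supported from below on the ball by an affine function of slope at most $c/4$. Then $\nabla G(E)$ is the ball of radius $c/4$. On $E$ we have $G\le c/4$ and $\nabla^2G\ge0$, and therefore
$$\det\nabla^2G\le4^n(\det G_{a\bar b})^2\le C .$$
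The area formula gives $|E|\ge c'$. On $E$ we have $F_\alpha\le F_\alpha(p_*)+C\sqrt S$, so (3.2) gives $F_\alpha(p_*)\ge-C\sqrt S$. Thus $U(\xi_*)\le u(p_*)+Cr\ell$, which proves the lemma. ∎

## 4. Improving the model at a smaller scale

**Proposition 4.1.** *Let $\mathcal K$ be a compact set of positive definite matrices. There are $\theta\in(0,\frac18]$, $\varepsilon_*>0$ and $C_*$ with the following property. Let $Q\in\mathcal K$, $\tau\in[\frac12,2]$ and $r^{-\delta}\le\varepsilon\le\varepsilon_*$. Suppose that $u\in C^\infty(M_r)$ satisfies*
$$\omega=\tau\beta+dd^cu>0,\qquad\omega^n=e^f\mu,\qquad|u-\Phi_Q|\le\varepsilon r^2,\qquad|f|\le\varepsilon_*\varepsilon .$$
*Then there are $Q'>0$ and an affine function $l(y)$ such that*
$$|Q'-Q|\le C_*\varepsilon,\qquad|l(y)|\le C_*\varepsilon r(r+|y|),\qquad|u-l-\Phi_{Q'}|\le\tfrac12\varepsilon(\theta r)^2\ \text{ on }M_{\theta r}.$$

*Proof.* The constants $\theta$ and $C_*$ are specified in Step 5 and depend only on $\mathcal K,n,k$. Suppose that no $\varepsilon_*$ works. Then there is a sequence of counterexamples with
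$$\varepsilon_j\to0,\qquad r_j\to\infty,\qquad \sup|f_j|=o(\varepsilon_j),\qquad Q_j\to Q_\infty .$$
Write $\pi_j=\pi_{r_j}$, $\Phi=\Phi_{Q_j}$ and $\mathcal L=\mathcal L_{Q_\infty}$. We often omit the index $j$. The inequality $\varepsilon\ge r^{-\delta}$ gives
$$\ell^{-2}=o(\varepsilon),\qquad\ell/r=o(\varepsilon),\qquad\varepsilon^m\ge r^{-1/4}.\tag{4.1}$$

Put $v_j=(u_j-\Phi)/(\varepsilon r^2)$. After passing to a subsequence, the closures of the sets $\{(\pi_j(p),v_j(p))\}$ converge in Hausdorff distance to a set $\Gamma\subset\overline{\mathcal B}\times[-1,1]$.

Over any compact subset of $\mathcal B_+$, the map $\pi_j$ is eventually a proper surjective submersion, by (2.2) and (3.1). So $\Gamma$ projects onto $\overline{\mathcal B}$. Let $v^+(\xi)$ and $v^-(\xi)$ be the largest and smallest elements of its fibre over $\xi$. These functions are upper and lower semicontinuous, respectively.

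Suppose $\chi$ is continuous and $v^+-\chi$ has a strict local maximum at $\xi_0\in\mathcal B$. Since $\pi_j$ is proper, $v_j-\chi\circ\pi_j$ has local maximum points $p_j$ with $\pi_j(p_j)\to\xi_0$. The same holds for $v^-$ and minima.

**Step 1: interior inequalities.** We claim the following, uniformly for $p$ over a compact subset of $\mathcal B_+$, for smooth $\chi$.

(i) If $v_j-\chi\circ\pi_j$ has a local maximum at $p$, then $\mathcal L_{j,p}\chi\ge-o(1)$ at $\pi_j(p)$. Here $\mathcal L_{j,p}$ is a linear operator without zeroth-order term, whose coefficients differ from those of $\mathcal L$ by $o(1)$. The errors do not depend on $\chi$.

(ii) If $v_j-\chi\circ\pi_j$ has a local minimum at $p$, then $\mathcal L\chi\le o(1)$ at $\pi_j(p)$. This is uniform for $\chi$ bounded in $C^2$.

For (i), put $\omega_\Phi=dd^c\Phi$. At $p$ we have $\omega_j\le\tau\beta+\omega_\Phi+\varepsilon\,dd^c\chi^{[r]}$. Take traces with respect to $\omega_\Phi$. By Lemma 2.1(a) and the arithmetic–geometric mean inequality, the left side has trace at least $n-o(\varepsilon)$. The trace of $\tau\beta$ is $O(\ell^{-2})=o(\varepsilon)$. Finally, $\mathcal L_{j,p}\chi:=\operatorname{tr}_{\omega_\Phi}dd^c\chi^{[r]}$ has the stated form by (2.1).

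For (ii), at $p$ we have $\omega_j\ge dd^c(\Phi+\varepsilon\chi)^{[r]}>0$. Lemma 2.1(a) gives $e^{f_j}\ge1+\varepsilon\mathcal L\chi+o(\varepsilon)$.

**Step 2: $v^+=v^-$ on $\mathcal B_+$.** Fix a point of $\mathcal B_+$, and let $O_\rho$ be the closed ball of small radius $\rho$ about it. Put
$$\varpi(\rho)=\max_{O_\rho}v^+-\min_{O_\rho}v^- .$$
It suffices to prove $\varpi(\rho/10)\le(1-c)\varpi(\rho)$, with $c>0$ independent of $\rho$.

Fix $\rho$ with $\varpi(\rho)>0$, and let $a_0=\min_{O_\rho}v^-$. Let $g_j^+(\xi)$ and $g_j^-(\xi)$ be the maximum and minimum of $(v_j-a_0)/\varpi(\rho)$ on $\pi_j^{-1}(\xi)$. Then $-o(1)\le g_j^\pm\le1+o(1)$ on $O_\rho$. Since $\pi_j$ is a smooth bundle with compact fibre there, $g_j^\pm$ are continuous and $g_j^-$ is semiconcave.

If $v^-\ge a_0+\varpi(\rho)/8$ on $O_{\rho/10}$, we are done. Otherwise, for all large $j$, we have $g_j^-<1/8$ at some point of $O_{\rho/8}$. For each $\xi'\in O_{\rho/8}$, minimize
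$$g_j^-(\xi)+4|\xi-\xi'|^2/\rho^2$$
over $\xi\in O_\rho$. Let $E_j$ be the set of all the minimizers. Each minimum is less than $3/8$. So $E_j\subset O_{\rho/2}$ and $g_j^-\le3/8$ on $E_j$.

By semiconcavity, $g_j^-$ is differentiable at points of $E_j$, and $\xi\mapsto\xi+\frac{\rho^2}8\nabla g_j^-(\xi)$ is a Lipschitz map from $E_j$ onto $O_{\rho/8}$. At almost every point of $E_j$, the function $g_j^-$ is twice differentiable, with $|\nabla g_j^-|\le8/\rho$ and $\nabla^2g_j^-\ge-8\rho^{-2}I$.

Suppose this Hessian had an eigenvalue at least $K\rho^{-2}$, with unit eigenvector $e$. Then a quadratic polynomial with Hessian $\rho^{-2}(Ke\otimes e-9I)$ would touch $g_j^-$ from below. For a fixed large $K$, independent of $\rho$, this contradicts (ii) once $j$ is large. So the Jacobian of the map is bounded, and the area formula gives $|E_j|\ge c|O_\rho|$.

Apply Lemma 3.1 with $\psi=\Phi-4\varepsilon\varpi(\rho)|\cdot-\xi'|^2/\rho^2$. By (4.1), it gives
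$$g_j^+\le g_j^-+o(1)\le\tfrac12\quad\text{on }E_j .$$
By (i), the nonnegative function $1+o(1)-g_j^+$ is a viscosity supersolution of a uniformly elliptic Pucci inequality, with bounded drift and right side $o(1)$. It is at least $1/2$ on $E_j$. The Krylov–Safonov weak Harnack inequality [CC, T] shows that it is at least $c$ on $O_{\rho/2}$ for large $j$. This proves the claim.

Thus $v:=v^+=v^-$ is continuous on $\mathcal B_+$. By Step 1, it is a viscosity solution of $\mathcal Lv=0$ there.

**Step 3: the boundary condition.** Let $q(y)$ be smooth and $\kappa>0$. We claim that at a point of $\mathcal B\cap\{s=0\}$,
$$v^+-q+\kappa s\ \text{ has no local maximum, and }\ v^--q-\kappa s\ \text{ has no local minimum.}\tag{4.2}$$

Suppose otherwise. Halving $\kappa$ and changing $q$ by a quadratic makes the extremum strict. Let $p_j$ be the corresponding extremum points in $M$, and put
$$s_j=s(p_j)/S,\qquad \gamma_j=\frac{\varepsilon\kappa}{b\,s_j^{1/m}} .$$
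Since $s_j\to0$, we have $\gamma_j/\varepsilon\to\infty$. At $p_j$,
$$dd^c\big(\Phi+\varepsilon(q\pm\kappa s)\big)^{[r]}=\omega(A_\pm,H),$$
where
$$A_\pm=\ell^2bs_j^{1/m}(1\pm\gamma_j),\qquad H=\operatorname{diag}\Big(Q_j+\varepsilon\nabla^2q,\ \tfrac bm\,s(p_j)^{1/m-1}\Big).$$

At a maximum point, $0<\omega_j\le\omega(A_-+2\Lambda,H)$. Since $\varepsilon\ell^2\to\infty$, this gives
$$0<\omega_j\le\omega\big(\ell^2bs_j^{1/m}(1-\gamma_j/2),\,H\big).$$
Lemma 2.1(c) forces $\gamma_j<2$. Hence $s_j\ge c\varepsilon^m\ge cr^{-1/4}$, so (2.2) applies. Lemma 2.1(a) then gives
$$e^{f_j}\le(1-\gamma_j/2)^{m-1}(1+O(\varepsilon)).$$
This is impossible, because $m\ge2$, $f_j=o(\varepsilon)$ and $\gamma_j/\varepsilon\to\infty$.

At a minimum point, $\omega_j\ge\omega(A_+,H)>0$. If $\gamma_j$ is bounded along a subsequence, then (2.2) applies again. We get $e^{f_j}\ge(1+\gamma_j)^{m-1}(1-O(\varepsilon))$, which is impossible.

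Suppose instead that $\gamma_j\to\infty$. We have $A_+\ge\kappa\varepsilon\ell^2\ge1$, and the last entry of $H$ is bounded because $s(p_j)\ge1$. Lemma 2.1(b) gives $e^{f_j}\ge c(1+\gamma_j)^{m-1}\to\infty$, which is also impossible. This proves (4.2).

**Step 4: expansion at the origin.** Use the coordinates $Y=(y',t)$, where
$$y'=\lambda Q_\infty^{1/2}y,\qquad t=\lambda\,\tfrac{2\sqrt{mb}}{m+1}\,s^{\frac{m+1}{2m}} .$$
Choose $\lambda=\lambda(\mathcal K)$ so that the closed unit half-ball lies in $\mathcal B$. After division by $\lambda^2$,
$$\mathcal L=\Delta_{y'}+\partial_t^2+\frac at\partial_t,\qquad a=\frac{m-1}{m+1}>0 .$$
We need three facts about smooth functions on the unit ball that are even in $t$.

First, they obey the weak maximum principle for $\mathcal L$. This holds because $\mathcal L=\Delta_{y'}+(1+a)\partial_t^2$ along $t=0$.

Second, every even polynomial agrees on the sphere with an even polynomial solution. Indeed, the map $P\mapsto\mathcal L((1-|Y|^2)P)$ preserves the even polynomials of degree at most $d$. It is injective by the maximum principle, and hence bijective.

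Third, let $\varphi$ be an even solution with $|\varphi|\le2$. Then
$$|\varphi-P|\le C|Y|^3\quad\text{for }|Y|\le\tfrac12,\tag{4.3}$$
where $P$ is an even polynomial of degree at most $2$, with bounded coefficients and $\mathcal LP=0$.

To prove (4.3), apply the maximum principle to $\vartheta^2|\nabla_{y'}\varphi|^2+C\varphi^2$, where $\vartheta$ is an even cutoff. Derivatives in $y'$ are again even solutions, so iterating bounds all of them in the interior. Next apply the identity
$$\varphi_t=-t^{-a}\int_0^t\sigma^a\Delta_{y'}\varphi(y',\sigma)\,d\sigma,$$
first to $\Delta_{y'}\varphi$ and then to $\varphi$. This gives
$$\varphi(y',t)=\varphi(y',0)-\frac{t^2}{2+2a}\Delta_{y'}\varphi(y',0)+O(t^4).$$
Taylor expansion in $y'$ yields (4.3).

Now extend $v^\pm$ evenly in $t$, and let $\Sigma=\{|y'|=1,t=0\}$. By the Weierstrass theorem and the first two facts, there are even polynomial solutions $\varphi_i$ with $|\varphi_i|\le2$ that converge to $v$ locally uniformly on the sphere minus $\Sigma$. Put
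$$G(Y)=\int_\Sigma|Y-Y'|^{-(k-2+a)}\,dY',$$
using counting measure if $k=2$. This is a positive, smooth, even solution away from $\Sigma$. It tends to $+\infty$ at $\Sigma$, because $\dim\Sigma=k-2$ and $a>0$.

For $\kappa>0$, consider $v^+-\varphi_i-\kappa G+\kappa s$ on the closed half-ball. It has no maximum with $|Y|<1$ and $t>0$, because $\mathcal Ls>0$. It has no maximum with $|Y|<1$ and $t=0$ either. This follows from (4.2), since near such a point $\varphi_i+\kappa G=q(y)+O(t^2)$ and $t^2=o(s)$.

On the hemisphere, this function is at most $C\kappa$ when $i$ is large. So $v^+\le\varphi_i+\kappa(G+C)$ on the half-ball. In the same way, $v^-\ge\varphi_i-\kappa(G+C)$.

Apply (4.3) to $\varphi_i$ and pass to a subsequence along which the quadratic polynomials converge. Then let $\kappa\to0$. In the original variables we obtain
$$|v^\pm-P|\le C_0\varrho^3\quad\text{for }\varrho\le C_0^{-1},\qquad P=l_\infty(y)+\tfrac12y\cdot Ey+\gamma\,\tfrac m{m+1}\,b\,s^{\frac{m+1}m},$$
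with $l_\infty$ affine. The constant $C_0$ and the bounds on $l_\infty,E,\gamma$ depend only on $\mathcal K,n,k$. The equation $\mathcal LP=0$ says that $\operatorname{tr}(Q_\infty^{-1}E)+m\gamma=0$.

**Step 5: conclusion.** The last identity is the linearization of $b^m\det Q=1$. Hence, uniformly on $\mathcal B$,
$$\Phi_{Q_j+\varepsilon E}-\Phi_{Q_j}=\varepsilon(P-l_\infty)+o(\varepsilon).$$
Take $\theta=\min\{1/8,1/(4C_0)\}$, and take $C_*$ larger than the bounds on $E$ and $l_\infty$. Then $Q'=Q_j+\varepsilon E$ and $l=\varepsilon\,l_\infty^{[r]}$ satisfy the conclusion for large $j$. This is a contradiction. ∎

## 5. Complete approximate solutions

From now on fix $Q$ and write $\Phi=\Phi_Q$. This is a smooth strictly plurisubharmonic exhaustion of $M$.

**Lemma 5.1.** *Let $0<\eta<1$. For all large $R$ there are an open set $\mathcal U$ with $M_R\subset\mathcal U\Subset M$ and a function $u\in C^\infty(\mathcal U)$ with the following properties. The form $\omega=\beta+dd^cu$ is a complete Kähler metric on each component of $\mathcal U$, and*
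$$\omega^n=e^{(u-\Phi)/R^2}\mu,\qquad\operatorname{Ric}\omega\ge-R^{-2}\omega,\tag{5.1}$$
$$u\ge\Phi-\eta R^2\ \text{ on }\mathcal U,\qquad u\le\Phi+2\eta R^2\ \text{ on }M_R .\tag{5.2}$$

*Proof.* Let $T$ be large, depending on $\eta$. On the half-space put $\Psi=\Phi-\kappa s$. Choose $\kappa>0$ so small that $\{\Psi\le T\}\subset\{\Phi\le T+1\}$ and $\kappa s\le\eta/2$ on $\{\Phi\le T+2\}$. Choose $T'\in(T+1,T+2)$ such that $T'R^2$ is a regular value of $\Phi$ on $M$. Put $\mathcal U=\{\Phi<T'R^2\}\subset M$.

**Existence.** We use the following theorem of Cheng and Yau [CY2, Thm. 4.4]. Let $\hat\omega$ be a complete Kähler metric of bounded geometry, let $F$ be bounded together with its derivatives, and let $K>0$. Then
$$(\hat\omega+dd^cv)^n=e^{Kv+F}\hat\omega^n$$
has a bounded smooth solution, and $\hat\omega+dd^cv$ is uniformly equivalent to $\hat\omega$.

Put $\phi=T'R^2-\Phi$. The metric $-dd^c\log\phi$ is their standard metric of bounded geometry on the strictly pseudoconvex set $\mathcal U$. In their charts, functions and forms that are smooth on $\overline{\mathcal U}$ have bounded derivatives. So
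$$\hat\omega=\beta-(n+1)R^2dd^c\log\phi$$
is also complete with bounded geometry. Moreover, $\phi^{n+1}\hat\omega^n$ is smooth and positive on $\overline{\mathcal U}$.

The theorem with $K=R^{-2}$ gives a complete solution $u=-(n+1)R^2\log\phi+v$ of the equation in (5.1). It tends to $+\infty$ at $\partial\mathcal U$. Finally,
$$\operatorname{Ric}\omega=-R^{-2}(\omega-\beta-dd^c\Phi)\ge-R^{-2}\omega .$$

In the rest of the proof we work at scale $r=R$. Functions on the half-space are evaluated at $\pi_R(p)$.

**Lower barrier.** The function $u-(\Phi+\kappa s)^{[R]}$ attains its minimum at some point $p$. There $\omega\ge dd^c(\Phi+\kappa s)^{[R]}$. Put $\gamma=\kappa/\Phi_s$.

If $\gamma$ exceeds a fixed large constant, Lemma 2.1(b) gives $\omega^n\ge c(1+\gamma)^{m-1}\mu\ge\mu$ at $p$. Otherwise (2.2) and Lemma 2.1(a) give $\omega^n\ge(1-o(1))\mu$. In both cases the equation gives $u(p)/R^2\ge\Phi-o(1)$. So the minimum is at least $-(\eta/2+o(1))R^2$. This proves the first inequality in (5.2).

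**Upper barrier.** Let $\chi(t)=-T\log(1-t/T)$. The function $u-(\chi\circ\Psi)^{[R]}$ attains its maximum over $\{\Psi\circ\pi_R<T\}$ at some point $p$. Write $\chi'(\Psi)=e^\lambda\ge\frac12$ there. For large $R$,
$$0<\omega\le\omega\big(\ell^2e^\lambda(\Phi_s-\kappa/2),\,H\big),\qquad H=e^\lambda J\Big(\nabla^2\Phi+\frac{e^\lambda}T\nabla\Psi\otimes\nabla\Psi\Big)J .$$
Lemma 2.1(c) gives $\Phi_s>\kappa/2$. Hence (2.2) applies and $|\Psi_s|\le\Phi_s$. It follows that
$$\nabla\Psi\cdot(\nabla^2\Phi)^{-1}\nabla\Psi\le y\cdot Qy+mb\,s^{\frac{m+1}m}\le(m+1)\Phi .$$
Apply Lemma 2.1(a) with $A=\ell^2e^\lambda\Phi_s$, and use $\Phi\le\Psi+1=T(1-e^{-\lambda})+1$. We get
$$\frac{u(p)}{R^2}-\Phi\le n\lambda+(m+1)\log\Big(1+\frac{e^\lambda\Phi}T\Big)+o(1)\le(n+m+1)\lambda+\frac{m+1}T+o(1).$$
Since $\chi(\Psi)=T\lambda$, this yields
$$\frac{u(p)}{R^2}-\chi(\Psi)\le\Big[(n+m+1)\lambda-T(\lambda-1+e^{-\lambda})\Big]+\frac{m+1}T+\frac\eta2+o(1).$$
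The supremum of the bracket over $\lambda\in\mathbb R$ is $O(1/T)$. So the right side is at most $\eta$ if first $T$ and then $R$ are large. On $\mathcal B$ we have $\chi(\Psi)\le\Phi+O(1/T)$. This proves the second inequality in (5.2). ∎

## 6. Proof of the Theorem

Take $u$ from Lemma 5.1, with $\eta$ small and $R$ large. All constants below are independent of $\eta$ and $R$.

### 6.1. Uniform bounds for the potential

Put $f=(u-\Phi)/R^2$ and $\tau=e^{-f(o)/n}=1+O(\eta)$. Then
$$(\tau\beta+dd^c(\tau u))^n=e^{f-f(o)}\mu .$$
We apply Proposition 4.1, with $\mathcal K$ a compact neighbourhood of $Q$. Set
$$r_\nu=\theta^\nu R,\qquad\varepsilon_\nu=2^{-\nu}\sqrt\eta+r_\nu^{-\delta}.$$
Fix a large constant $r_*>\varrho(o)$, and let $N$ be the last index with $r_N\ge r_*$. Then $\sum_{\nu\le N}\varepsilon_\nu\le2\sqrt\eta+Cr_*^{-\delta}$. We take $r_*$ large and $\eta$ small, so that this sum is less than both $\varepsilon_*$ and $C_*^{-1}\operatorname{dist}(Q,\partial\mathcal K)$.

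We construct $Q_\nu\in\mathcal K$ and affine functions $l_\nu(y)$, for $0\le\nu\le N$, such that
$$|\tau u-l_\nu-\Phi_{Q_\nu}|\le\varepsilon_\nu r_\nu^2\quad\text{on }M_{r_\nu},\tag{6.1}$$
and, for $\nu<N$,
$$|Q_{\nu+1}-Q_\nu|\le C_*\varepsilon_\nu,\qquad|l_{\nu+1}-l_\nu|\le C_*\varepsilon_\nu r_\nu(r_\nu+|y|).\tag{6.2}$$

Start with $Q_0=Q$ and $l_0=0$. Then (6.1) follows from (5.2), since $C\eta\le\sqrt\eta$.

Suppose the construction has reached the index $\nu<N$. By (6.2), the slope of $l_\nu$ is at most $CR$. So $u-\Phi$ oscillates by at most $CRr_\nu$ on $M_{r_\nu}$. Combining this with (5.2) and $\theta\le1/8$, we find on $M_{r_\nu}$ that
$$|f-f(o)|\le C\min\{\eta,\theta^\nu\}\le C\eta^{2/3}2^{-\nu}\le\varepsilon_*\varepsilon_\nu ,$$
provided $\eta$ is small. Since $l_\nu(y)$ is pluriharmonic, Proposition 4.1 applies to $\tau u-l_\nu$. It gives the next step, because $\varepsilon_\nu/2\le\varepsilon_{\nu+1}$.

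Put $\hat u=\tau u-l_N$. Summing (6.2) gives
$$|Q_\nu-Q|\le C(\sqrt\eta+r_\nu^{-\delta}),\qquad|l_N-l_\nu|\le C(\sqrt\eta+r_\nu^{-\delta})\,r_\nu(r_\nu+|y|).$$
At a point of $M_R$, use (6.1) with the largest $\nu\le N$ such that the point lies in $M_{r_\nu}$. Then $r_\nu\le C\varrho$, and we obtain
$$|\hat u-\Phi|\le C\big(\sqrt\eta\,\varrho^2+\varrho^{2-\delta}\big)\quad\text{on }M_R.\tag{6.3}$$
On $\mathcal U\setminus M_R$, use the lower bound in (5.2) and the bound for $l_N-l_0$. Together with (6.3), these give
$$\hat u\ge\tfrac12\Phi-C_2\quad\text{on all of }\mathcal U.\tag{6.4}$$

### 6.2. A distance estimate

The metric $\tau\omega=\tau\beta+dd^c\hat u$ is complete, and its Ricci curvature is at least $-2R^{-2}$. Let $d$ be its distance function and $P_t$ its heat semigroup, on a component of $\mathcal U$. The Ricci bound implies $P_t1=1$.

The function $\Phi$ is bounded and subharmonic on $\mathcal U$, so $\Phi\le P_t\Phi$. By (6.4), the function $\hat u+C_2$ is positive. Its Laplacian is at most a dimensional constant, because $\beta\ge0$. Minimality of the heat semigroup gives
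$$P_t(\hat u+C_2)\le\hat u+C_2+Ct .$$

Let $p'\in M_R$ and $d(p,p')\le R$, and put $t=1+d(p,p')^2$. Since $t\le 2R^2$, the Li–Yau Harnack inequality [LY] gives $P_t\Phi(p)\le CP_{2t}\Phi(p')$ with $C=C(n)$. Hence, by (6.4),
$$\Phi(p)\le CP_{2t}\Phi(p')\le C\big(\hat u(p')+C_2+t\big).$$
With (6.3), this gives
$$\varrho(p)\le C\big(\varrho(p')+d(p,p')\big).\tag{6.5}$$

### 6.3. The limit

Choose $\eta_j\to0$ and sufficiently large $R_j\to\infty$. Write $\omega_j=\tau_j\beta+dd^c\hat u_j$ for the resulting metrics.

Embed the affine manifold $M$ in a complex vector space, and fix a compact set $K\subset M$. By (6.5), the unit $\omega_j$-balls centred on $K$ lie in a compact set independent of $j$. On these balls, the real and imaginary parts of the coordinate functions are harmonic and uniformly bounded. The Cheng–Yau gradient estimate [CY1] bounds their gradients on $K$. Hence $\omega_j\ge c_K\omega_0$ on $K$.

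By (5.2), $\omega_j^n/\mu\to1$ uniformly on $K$. So we also have $\omega_j\le C_K\omega_0$ on $K$.

Together with (6.3), this bounds $\hat u_j$ in $C^{1,\alpha}_{\rm loc}$. The same then holds for
$$f_j=R_j^{-2}\big(\tau_j^{-1}(\hat u_j+l_N)-\Phi\big).$$
The complex Evans–Krylov estimate with Hölder right side [W] and the Schauder estimates now bound all derivatives locally.

A subsequence of $\hat u_j$ therefore converges smoothly on compact sets to a function $u_\infty$. The form $\omega_\infty=\beta+dd^cu_\infty$ is Kähler, and
$$\omega_\infty^n=\mu,\qquad|u_\infty-\Phi|\le C\varrho^{2-\delta}.$$

**Completeness.** The $\omega_j$-length of any fixed path from $o$ to $p$ converges to its $\omega_\infty$-length. So (6.5) gives
$$\varrho(p)\le C\big(1+d_{\omega_\infty}(o,p)\big).$$
Since $\varrho$ is proper, $\omega_\infty$ is complete.

**Volume.** The last inequality gives $B(o,r)\subset M_{Cr}$ for $r\ge1$. Since $\Omega$ has logarithmic poles, the preimages of unit cubes under $(x_1,\dots,x_k)$ have uniformly bounded $\mu$-measure. The set $M_{Cr}$ is covered by $O(r^{k-1+2m/(m+1)})$ such preimages. This proves the volume bound.

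**Dependence on $Q$.** Suppose $Q$ and $Q'$ give the same form. Then the difference of their potentials is pluriharmonic. In a chart of Section 3, set $w=0$ and average this difference over the arguments of $z_1,\dots,z_k$. The result is an affine function of $\operatorname{Re}\zeta$.

Consider a ray $\operatorname{Re}\zeta=\lambda a$ with $a\in(0,\infty)^k$, and put $y_a=(a_i-a_k)_{i<k}$. Since $(m+1)/m<2$, along this ray the average equals
$$\tfrac12\lambda^2\,y_a\cdot(Q-Q')y_a+o(\lambda^2).$$
The vectors $y_a$ fill $\mathbb R^{k-1}$, so $Q=Q'$. This completes the proof of the Theorem. ∎

## References

[B] Z. Błocki, On uniform estimate in Calabi–Yau theorem, *Sci. China Ser. A* 48 (2005).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CFT] T. Collins, B. Firester, F. Tong, Homogeneous optimal transport maps between oblique cones, arXiv:2511.01692.

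[CGZ] D. Coman, V. Guedj, A. Zeriahi, Extension of plurisubharmonic functions with growth control, *J. Reine Angew. Math.* 676 (2013).

[CL] T. Collins, Y. Li, Complete Calabi–Yau metrics in the complement of two divisors, *Duke Math. J.* 173 (2024).

[CS] S.-K. Chiu, G. Székelyhidi, Higher regularity for singular Kähler metrics, *Duke Math. J.* 172 (2023).

[CT] T. Collins, F. Tong, Boundary regularity of optimal transport maps on convex domains, arXiv:2507.05395.

[CTY] T. Collins, F. Tong, S.-T. Yau, A free boundary Monge–Ampère equation and applications to complete Calabi–Yau metrics, arXiv:2402.10111.

[CY1] S.-Y. Cheng, S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, *Comm. Pure Appl. Math.* 28 (1975).

[CY2] S.-Y. Cheng, S.-T. Yau, On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation, *Comm. Pure Appl. Math.* 33 (1980).

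[KO] S. Kobayashi, T. Ochiai, Characterizations of complex projective spaces and hyperquadrics, *J. Math. Kyoto Univ.* 13 (1973).

[L] J. Liu, Complete Ricci-flat Kähler metrics with prescribed asymptotic cones, arXiv:2612.13279.

[LLMZ] J. Li, Y. Liu, X.-N. Ma, D. Zhang, Quadratic splitting for a weighted Monge–Ampère equation on $(0,\infty)^l\times\mathbb R^m$, arXiv:2611.24760.

[LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[Sa] B. Santoro, On the asymptotic expansion of complete Ricci-flat Kähler metrics on quasi-projective manifolds, arXiv:1205.1027.

[Sv] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).

[T] N. Trudinger, Comparison principles and pointwise estimates for viscosity solutions of nonlinear elliptic equations, *Rev. Mat. Iberoamericana* 4 (1988).

[TY] G. Tian, S.-T. Yau, Complete Kähler manifolds with zero Ricci curvature I, *J. Amer. Math. Soc.* 3 (1990).

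[W] Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations, *Math. Res. Lett.* 19 (2012).

[Y] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).
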